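\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\Nb}{\mathscr{N}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\llcorner}

\begin{document}
\title{A Bombieri--Giusti theorem for Allen--Cahn minimizers, in every dimension and for any number of phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bombieri and Giusti showed that area minimizing boundaries, however singular, are connected in a quantitative sense: they support Poincar\'e and Harnack inequalities with dimensional constants. Jerison has proposed that the level sets of least energy solutions of semilinear equations should behave in the same way.

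We prove this for the transition layer of local minimizers of the Allen--Cahn energy, scalar or vector valued, with any finite number of nondegenerate wells and in every dimension. The layer is uniformly locally connected and supports Sobolev--Poincar\'e and Harnack inequalities, with constants independent of its thickness and of the boundary data. These conclusions hold if and only if the surface tensions satisfy the strict triangle inequality.

In particular, under this condition, every entire minimizer has a connected diffuse interface. For the scalar equation we also show that a nonconstant entire minimizer has exactly two nodal domains and a connected zero set.
\end{abstract}

\section{Introduction}
Let $n\geq2$, $m\geq1$ and $\epsilon>0$. For maps $v$ from an open set $O\subset\R^n$ to $\R^m$ consider the energy
\begin{equation}
J^\epsilon_O(v)=\int_Oe_\epsilon(v)\,dx,\qquad e_\epsilon(v)=\frac\epsilon2|\nabla v|^2+\frac1\epsilon W(v).
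\end{equation}
The potential defines the metric $d_W(z,z')=\inf\int\sqrt{2W(\gamma)}\,|\gamma'|$, the infimum being over Lipschitz paths from $z$ to $z'$. Our hypotheses are the following.
\begin{description}
\item[$h_1$] $W\geq0$ is smooth, its zero set $A$ consists of $N\geq2$ points, and $W_{zz}(a)>0$ for $a\in A$. For some $M_0$, $W_z(z)\cdot z>0$ when $|z|\geq M_0$.
\item[$h_2$] The surface tensions $\sigma_{ab}=d_W(a,b)$ satisfy $\sigma_{ab}<\sigma_{ap}+\sigma_{pb}$ whenever $a,b,p\in A$ are distinct.
\end{description}
Condition $h_2$ is empty if $N=2$. No symmetry is required, and the heteroclinic connections may be nonunique or degenerate.

Fix $M\geq M_0$. A \emph{minimizer in $O$} is a map $u\in H^1_{\rm loc}(O;\R^m)$ with $|u|\leq M$ such that $J^\epsilon_U(u)\leq J^\epsilon_U(u+\varphi)$ for all open $U\Subset O$ and all bounded $\varphi\in H^1_0(U;\R^m)$. It is \emph{entire} if $O=\R^n$. Its \emph{diffuse interface} and its \emph{transition layer} are
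\begin{equation}
\I^\delta=\{x\in O:\dist(u(x),A)>\delta\},\qquad\Nb=\{x\in O:\dist(x,\I^\delta)<\epsilon\}.
\end{equation}

By a theorem of Almgren and De Giorgi, an area minimizing boundary in $\R^n$ is indecomposable. Bombieri and Giusti \cite{BG} started from this fact and obtained Poincar\'e and Harnack inequalities on such a boundary, valid across its singularities. Jerison \cite[Sections 1 and 5]{J} proposed to extend these quantitative forms of connectivity to level sets in semilinear problems, the Allen--Cahn equation among them. For the one-phase free boundary problem see \cite{DSJ}.

For Allen--Cahn minimizers even the qualitative question appears to have been open: is the interface of an entire minimizer connected? In the scalar case with $n\leq7$ it is, because minimizers are one-dimensional \cite{Sa}. For $n\geq8$ there are nonflat minimizers \cite{LWW} and no classification is known. For systems, singular limits occur already in the plane. The junction solutions studied in \cite{AG,SS,G1,AFG,G2} concern $n=2,3$ and specific limit cones. Convergence to a minimal partition \cite{B,CC} does not settle the question, since it does not detect gaps of width $o(1)$. Our first result answers it, in a scale invariant form.

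\begin{theorem}\label{T1}
Assume $h_1$ and $h_2$. There is $\delta_0>0$, and for each $\delta\in(0,\delta_0]$ there is $\Lambda=\Lambda(n,W,M,\delta)$, with the following property. If $r\geq\epsilon$ and $u$ is a minimizer in $O=B_{\Lambda r}(x_0)$, then $\I^\delta\cap B_r(x_0)$ lies in a single connected component of $\I^\delta$. In particular, $\I^\delta$ is connected for every entire minimizer.
\end{theorem}

The closest earlier results are global statements in bounded domains. Sternberg and Zumbrun \cite{SZ} obtained connectivity for stable scalar solutions with a mass constraint, when the domain is strictly convex and $\epsilon$ is small. Fusco \cite{F} obtained it for vector minimizers of the Dirichlet problem, under connectivity assumptions on the boundary and on the trace of each phase. Theorem \ref{T1} uses no boundary information. For example, it implies that for arbitrary bounded Dirichlet data the number of components of $\I^\delta$ meeting a fixed compact subset of the domain stays bounded as $\epsilon\to0$.

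The next theorem is the diffuse counterpart of the inequality of Bombieri and Giusti.

\begin{theorem}\label{T2}
Assume $h_1$ and $h_2$, let $\delta\in(0,\delta_0]$, and set $\kappa=\frac n{n-1}$. There are $\Lambda$ and $C$, depending only on $n,W,M,\delta$, such that the following holds. Let $r\geq\epsilon$, let $u$ be a minimizer in $B_{\Lambda r}(x_0)$ with $x_0\in\I^\delta$, and let $\lambda$ be Lebesgue measure on $\Nb$ divided by $\epsilon r^{n-1}$. Then
\begin{enumerate}
\item[(i)] $C^{-1}\leq\lambda(B_r(x_0))\leq C$.
\item[(ii)] Every $f\in W^{1,1}(\Nb)$ satisfies
\[
\inf_{\xi\in\R}\Big(\int_{B_r(x_0)}|f-\xi|^\kappa d\lambda\Big)^{1/\kappa}\leq Cr\int_{B_{\Lambda r}(x_0)}|\nabla f|\,d\lambda.
\]
\item[(iii)] Any two points of $\Nb\cap B_r(x_0)$ are joined in $\Nb$ by a path of length at most $Cr$.
\end{enumerate}
Moreover, if $n\geq3$ and $u$ is entire, then $\I^\delta\setminus\bar B_R$ has at most one unbounded component for each $R$.
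\end{theorem}

\begin{corollary}\label{Har}
Let $\mathbf a(x)$ be a measurable symmetric matrix with eigenvalues in $[\beta^{-1},\beta]$. In the setting of Theorem \ref{T2}, with a larger $\Lambda$, let $0\leq h\in H^1(\Nb)$ satisfy $\int_\Nb\mathbf a\nabla h\cdot\nabla\varphi=0$ for every $\varphi\in H^1(\Nb)$ vanishing near $\partial B_{\Lambda r}(x_0)$. Then
\[
\sup_{\Nb\cap B_r(x_0)}h\leq C(n,W,M,\delta,\beta)\inf_{\Nb\cap B_r(x_0)}h.
\]
On the layer of an entire minimizer, every nonnegative solution of this Neumann problem is constant.
\end{corollary}

With two wells we can also describe the phases. Statements (i) and (ii) below are the corkscrew and Harnack chain conditions that define nontangentially accessible domains, at scales larger than $\epsilon$. Their role for minimal surfaces and free boundaries is discussed in \cite{J}, partly on the basis of joint work of David and Jerison.

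\begin{theorem}\label{T3}
Assume $h_1$ with $A=\{a,b\}$. Let $u$ be an entire minimizer, let $\delta\in(0,\delta_0]$, and set $\Omega_a=\{|u-a|\leq\delta\}$. With constants independent of $u$ and $\epsilon$:
\begin{enumerate}
\item[(i)] If $x\in\I^\delta\cup\Omega_a$ and $r\geq C\epsilon$, then $B_r(x)\cap\Omega_a$ contains a ball of radius $r/C$.
\item[(ii)] For each $T$ there is $C_T$ such that, if $B_\rho(x)\cup B_\rho(y)\subset\Omega_a$, $|x-y|\leq T\rho$ and $\rho\geq C_T\epsilon$, then $x$ and $y$ are joined by a path of length at most $C_T\rho$ whose $\rho/C_T$-neighborhood lies in $\Omega_a$.
\item[(iii)] If $m=1$, $W(z)=\frac14(1-z^2)^2$ and $u$ is not constant, then $\{u>0\}$, $\{u<0\}$ and $\{u=0\}$ are nonempty and connected.
\end{enumerate}
\end{theorem}

Without minimality the zero set of a bounded entire solution can have compact components \cite{EP}. Solutions that are merely stable, which also belong to the program of \cite{J}, are not treated here. The hypothesis $h_2$ cannot be weakened.

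\begin{proposition}\label{Nec}
If $W$ satisfies $h_1$ but not $h_2$, then for every small $\delta>0$ the local statement of Theorem \ref{T1} and the inequalities in Theorem \ref{T2}(ii) and Corollary \ref{Har} fail, whatever the constants.
\end{proposition}

The proofs use no regularity theory for minimal partitions and no monotonicity formula for $J^\epsilon$. Suppose that a set with small boundary splits the interface in two. In the limit $\epsilon\to0$ each part is a stationary varifold. A topological argument shows that the parts cannot share a sheet or a junction of codimension two. Dimension reduction and an argument of Frankel type exclude all other contacts.

Theorem \ref{T1} is proved in Section \ref{S2}, and Theorem \ref{T2} with its corollary in Section \ref{S3}. Section \ref{S4} treats two wells and Section \ref{S5} the necessity of $h_2$. The Appendix collects the basic estimates, which use only $h_1$.

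\section{Proof of Theorem \ref{T1}.}\label{S2}
Fix $\delta_1>0$ so that the balls $\bar B_{4\delta_1}(a)$, $a\in A$, are disjoint and $W_{zz}$ is positive definite on them. Positive constants $c,C$ may depend on $n,W,M,\delta$. The constants $C_0,C_1$ do not depend on $\delta$.

Choose $C_1$ with $d_W(a,z)\leq C_1|z-a|^2$ for $|z-a|\leq\delta_1$. Let $\tau>0$ be smaller than all the numbers $\sigma_{ap}+\sigma_{pb}-\sigma_{ab}$ in $h_2$, and smaller than the $d_W$-distance between $\{\dist(\cdot,A)\leq\delta_1/2\}$ and $\{\dist(\cdot,A)\geq\delta_1\}$. We fix $\delta_0$ so that
\begin{equation}\label{d0}
0<\delta_0\leq\delta_1/2,\qquad(4C_1+1)\delta_0^2<\tau.
\end{equation}

\subsection{Every component is large.}
We use the following theorem of Czarnecki, Kulczycki and Lubawski \cite{CKL}.
\begin{equation}\label{ckl}
\text{A domain in $\R^n$ with connected complement has connected boundary.}
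\end{equation}
Fusco \cite[Lemma 2.1]{F} combined this theorem with the maximum principle for vector minimizers. The next lemma is a quantitative version of that argument, in which a localized density estimate replaces the maximum principle.

\begin{lemma}\label{large}
Let $u$ be a minimizer in $O$, where $O$ is a ball or $\R^n$. Let $\delta\leq\delta_1$, and let $G$ be a component of $\I^\delta$. If $x\in G$, $r\geq C\epsilon$ and $B_{2r}(x)\subset O$, then
\[
|G\cap\I^{\delta_1}\cap B_r(x)|\geq c\,\epsilon r^{n-1}.
\]
\end{lemma}
\begin{proof}
1. Take $\epsilon=1$. By Lemma \ref{climb}, each point of $G\cap B_r(x)$ is within distance $C$ of a point of $G$ where $\dist(u,A)\geq2\delta_1$. By \eqref{basic}, the latter is the center of a ball of radius $c$ contained in $G\cap\I^{\delta_1}$. Let $x'$ be such a point for $x$. Set $B=B_{r/2}(x')$ and $G^1=\{\dist(\cdot,G)<1\}$. Then $|G^1\cap B|\leq C|G\cap\I^{\delta_1}\cap B_r(x)|$. It suffices to exclude $|G^1\cap B|\leq\eta r^{n-1}$ with $\eta$ small and $r$ large.

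2. A segment of length at least $1$ that meets $G$ has length at least $1$ inside $G^1$. On the other hand,
\[
\int_B\int_B\Ha^1([p,y]\cap G^1)\,dp\,dy\leq2^nr|B|\,|G^1\cap B|.
\]
So for some $p\in B$ the set $Y=\{y\in B:[p,y]\cap G\neq\emptyset\}$ satisfies $|Y|\leq C\eta r^n+|B_1|<|B|$. In particular $p\notin G$. Let $U$ be the component of $O\setminus G$ containing $p$, and let $D=O\setminus U$. Then $D$ is open, $G\subset D$, and $D\cap B\subset Y$.

3. In a connected space, removing a component of the complement of a connected set leaves a connected set \cite[\S46.III]{Ku}. Thus $D$ is connected. Since $O$ is homeomorphic to $\R^n$, \eqref{ckl} shows that $\partial D\cap O$ is connected. It is contained in $\partial G\cap O$, where $\dist(u,A)=\delta$. Hence there is a \emph{single} $a\in A$ with $|u-a|=\delta$ on $\partial D\cap O$. Lemma \ref{dens}, applied at $x'$, gives $|Y|\geq|D\cap B|\geq cr^n$. This is impossible for small $\eta$ and large $r$.
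\end{proof}

\subsection{Sheets and junctions of codimension two.}
A sequence $u_k$ is \emph{admissible} if $u_k$ is a minimizer of $J^{\epsilon_k}$ in $O_k$, where $\epsilon_k\to0$ and each compact set is eventually contained in $O_k$. We write $e_k=e_{\epsilon_k}(u_k)$, $\mu_k=e_k\,dx$, and $\I_k^\delta$ for the diffuse interface. By Lemma \ref{limit}, along a subsequence $u_k$ converges to a minimizing partition $\chi:\R^n\to A$ and $\mu_k$ converges to its weighted interface measure $\mu$. We always pass to such a subsequence and set $\Sigma=\spt\mu$.

A \emph{book} is a finite union of at least two half-hyperplanes $H_j$, the pages, whose common boundary is an $(n-2)$-dimensional subspace $L$. A hyperplane is a book with two pages.

\begin{lemma}\label{book}
Let $u_k$ be admissible, let $\Sigma$ be a book, and let $\delta\leq\delta_0$. Let $f_k:O_k\to[0,1]$ be Borel functions, locally Lipschitz in $\I_k^\delta$, such that
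\begin{equation}\label{small}
\int_{B_\rho\cap\I_k^\delta}|\nabla f_k|\,d\mu_k\to0\quad\text{for every }\rho.
\end{equation}
Then $\liminf\mu_k(B_1\cap\I_k^{\delta_1})>0$, and there is $\xi\in[0,1]$ such that, along a subsequence and for every $\rho$,
\begin{equation}\label{const}
\int_{B_\rho\cap\I_k^{\delta_1}}|f_k-\xi|\,d\mu_k\to0,\qquad\limsup\int_{B_\rho}|f_k-\xi|\,d\mu_k\leq C_0\delta^2\mu(B_{\rho+1}).
\end{equation}
\end{lemma}
\begin{proof}
1. For $b\in A$ choose $\psi_b\in C_c^\infty(B_{3\delta_1}(b))$ equal to $1$ on $B_{2\delta_1}(b)$. Then $|\nabla(\psi_b\circ u_k)|\leq Ce_k\mathbf 1_{\I_k^{\delta_1}}$. The field $Z_k=f_k\nabla(\psi_b\circ u_k)$ is locally Lipschitz in $O_k$, and \eqref{small} gives
\begin{equation}\label{curl}
\operatorname{curl}Z_k=\nabla f_k\wedge\nabla(\psi_b\circ u_k)\to0\quad\text{in }L^1_{\rm loc}.
\end{equation}

2. Let $Q=Q'\times(-s,s)$ be an open cube, with coordinates $(y,t)$, that is bisected by a page $\{t=0\}$ and whose closure misses $L$ and the other pages. Say $\chi=a$ for $t<0$ and $\chi=b$ for $t>0$. Set $E_k(y)=\int_{-s}^se_k(y,t)\,dt$. Since $u_k\to\chi$ uniformly near the top and bottom faces, $E_k\geq\sigma_{ab}-o(1)$ uniformly. Also $\int E_k\to\sigma_{ab}|Q'|$. Therefore $E_k\to\sigma_{ab}$ in $L^1(Q')$. Call $y$ \emph{good} if $E_k(y)\leq\sigma_{ab}+\delta^2$. The union of the other fibers has $\mu_k$-measure $o(1)$.

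For large $k$, on a good fiber $u_k$ cannot meet $\bar B_\delta(p)$ for a third well $p$. Indeed, by \eqref{d0}, this would cost at least
\[
\sigma_{ap}+\sigma_{pb}-4C_1\delta^2>\sigma_{ab}+\delta^2.
\]
Let $t_1$ be the first time at which $u_k\in\bar B_\delta(b)$, and let $t_0$ be the last earlier time at which $u_k\in\bar B_\delta(a)$. The segment $\ell_y=\{y\}\times(t_0,t_1)$ lies in $\I_k^\delta$ and carries energy at least $\sigma_{ab}-2C_1\delta^2$. The rest of the fiber carries at most $(2C_1+1)\delta^2<\tau$, so it does not meet $\I_k^{\delta_1}$.

3. Let $g_k(y)=\int_{-s}^s(Z_k)_n(y,t)\,dt$. These functions are bounded in $L^1(Q')$. As $Z_k$ vanishes near the top and bottom faces, \eqref{curl} gives $\|\nabla g_k\|_{L^1(Q')}\to0$. Hence, along a subsequence, $g_k$ tends to a constant $\xi_Q$ in $L^1(Q')$.

On a good fiber, $\partial_t(\psi_b\circ u_k)$ is supported in $\ell_y$, has integral $1$, and has $L^1$ norm at most $C$. Since $e_k\geq c/\epsilon_k$ on $\ell_y$,
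\[
\sup_{\ell_y}|f_k-g_k(y)|\leq C\int_{\ell_y}|\nabla f_k|\,dt\leq C\epsilon_k\int_{\ell_y}|\nabla f_k|\,e_k\,dt.
\]
Integrating over good $y$ and using Step 2, we obtain
\begin{equation}\label{cube}
\int_{Q\cap\I_k^{\delta_1}}|f_k-\xi_Q|\,d\mu_k\to0,\qquad\limsup\int_Q|f_k-\xi_Q|\,d\mu_k\leq(2C_1+1)\delta^2|Q'|.
\end{equation}
For the second relation we used $\xi_Q\in[0,1]$. This follows from the first, because every fiber crosses from $\psi_b=0$ to $\psi_b=1$, so that $\mu_k(Q\cap\I_k^{\delta_1})\geq c|Q'|$.

Cover $\Sigma\setminus L$ by countably many such cubes, of diameter less than $\frac12$ and with overlap on $\Sigma$ bounded in terms of $n$. Pass to a diagonal subsequence. The last lower bound, applied in a smaller cube, shows that two cubes overlapping on a page have the same constant. Thus $\xi_Q$ has a single value $\xi_j$ on the page $H_j$. Since $\mu(L)=0$, \eqref{const} follows from \eqref{cube} once all the $\xi_j$ are shown to be equal.

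4. Distinct sectors of $\R^n\setminus\Sigma$ carry distinct values of $\chi$. Suppose instead that two sectors have the value $a$. One of the two closed wedges between them, call it $V$, has opening less than $\pi$. Let $w\perp L$ be its unit bisector. Let $\Psi_t(x)=x+t\varphi(x)w$, where $0\leq\varphi\in C_c^\infty$ is not identically zero on $L$. For small $t>0$ we have $\Psi_t(V)\subset V$.

Define a competitor equal to $\chi\circ\Psi_t^{-1}$ in $\Psi_t(V)$, to $a$ in $V\setminus\Psi_t(V)$, and to $\chi$ elsewhere. This replaces each page $H_j\subset V$ by $\Psi_t(H_j)$, with the same tension $\sigma_j$. If $w_j\perp L$ is the unit vector pointing into $H_j$, the derivative of the energy at $t=0$ is
\[
-\sum_{H_j\subset V}\sigma_j\,(w\cdot w_j)\int_L\varphi\,d\Ha^{n-2}<0.
\]
This contradicts the minimality of $\chi$.

5. Let $S$ be the sector between consecutive pages $H_j,H_{j+1}$, and let $b$ be the value of $\chi$ on $S$. By Step 4, $\psi_b\circ u_k\to\mathbf 1_S$. From $|Z_k|\leq Ce_k\mathbf 1_{\I_k^{\delta_1}}$, \eqref{cube} and $\mu(L)=0$ we get
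\[
Z_k\rightharpoonup\xi_jD\mathbf 1_S+(\xi_{j+1}-\xi_j)D\mathbf 1_S\res H_{j+1}.
\]
The limit is curl free by \eqref{curl}. The curl of $D\mathbf 1_S\res H_{j+1}$ is a nonzero constant multiple of $\Ha^{n-2}\res L$. Therefore $\xi_{j+1}=\xi_j$.
\end{proof}

\subsection{Indecomposability of the limit.}
A pair of measures $(\mu',\mu'')$ is a \emph{splitting} if there are an admissible sequence and locally Lipschitz functions $f_k:O_k\to[0,1]$ such that $f_k\mu_k\rightharpoonup\mu'$, $(1-f_k)\mu_k\rightharpoonup\mu''$, and
\begin{equation}\label{split}
\int_{B_\rho}\big(|\nabla f_k|+f_k(1-f_k)\big)\,d\mu_k\to0\quad\text{for every }\rho.
\end{equation}
The set of splittings is invariant under the rescalings $\mu\mapsto r^{1-n}\mu(x+r\,\cdot)$. By a diagonal argument it is closed under weak limits. By the bound $\mu(B_r(x))\leq Cr^{n-1}$ it is compact.

\begin{proposition}\label{indec}
In every splitting, $\mu'=0$ or $\mu''=0$.
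\end{proposition}

We need three standard facts about a stationary rectifiable $(n-1)$-varifold in $\R^n$ whose real multiplicity is bounded below by a positive constant. Let $F$ be its support.
\begin{description}
\item[(V1)] The mass ratios are nondecreasing in the radius and are bounded below at points of $F$. Tangent varifolds are cones, and so are blow-downs if the mass ratios are bounded. A tangent cone to a cone at $x\neq0$ is invariant along $x$ \cite{Si}.
\item[(V2)] The points of $F$ where no tangent cone is invariant along an $(n-2)$-dimensional subspace form a set of Hausdorff dimension at most $n-3$. This set is empty if $n=2$ \cite{W1}.
\item[(V3)] If $\phi$ is smooth, $\phi|_F$ has a local maximum at $y$, and $\nabla\phi(y)\neq0$, then the trace of $D^2\phi(y)$ on $\nabla\phi(y)^\perp$ is at most $0$ \cite{W2}.
\end{description}
A nonzero cone of this kind that is invariant along an $(n-2)$-dimensional subspace is supported on a book.

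Steps 3--5 below follow a classical scheme, which goes back to Frankel \cite{Fr}. See \cite{Il,Wi} for strong maximum principles for singular minimal hypersurfaces, and \cite{HM,MN} for related connectivity results on clusters with equal tensions.

\begin{proof}[Proof of Proposition \ref{indec}]
1. Suppose first that $\Sigma=\spt(\mu'+\mu'')$ is a book. Lemma \ref{book} applies for every $\delta\leq\delta_0$, and \eqref{split} forces $\xi\in\{0,1\}$. So one of $\mu',\mu''$ gives mass at most $C_0\delta^2\mu(B_{\rho+1})$ to $B_\rho$, for all $\rho$. Letting $\delta\to0$, we see that one of them vanishes.

2. For a general splitting write $\mu'=\theta\mu$. At $\mu$-almost every $x$ the blow-up of the pair is $(\theta(x)\pi,(1-\theta(x))\pi)$, where $\pi$ is a positive multiple of $\Ha^{n-1}$ on a hyperplane. By Step 1, $\theta(x)\in\{0,1\}$. Together with Lemma \ref{limit}(iii), this shows that $\mu'$ and $\mu''$ are stationary rectifiable varifolds with multiplicity at least $\min_{a\neq b}\sigma_{ab}$.

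3. Suppose that some splitting has both parts nonzero. Its blow-down is a splitting into two nonzero cones. Among all such splittings choose one whose subspace $L$ of common translation invariance has maximal dimension. Let $F',F''$ be the supports. Then $F'\cap F''=L$, since blowing up at any other common point would enlarge $L$.

By Step 1, the codimension $l$ of $L$ is at least $3$. Identify $L^\perp$ with $\R^l$. The links $S'=F'\cap\mathbb S^{l-1}$ and $S''=F''\cap\mathbb S^{l-1}$ are disjoint and compact. Neither is a single point, since $F'$ and $F''$ have positive $\Ha^{n-1}$ measure. Their spherical distance is therefore $2\alpha$, with $0<\alpha<\pi/2$.

4. The function $d=\dist(\cdot,F')$ is locally semiconcave outside $F'$. We claim that $\Delta d(x)\leq0$ at each $x\notin F'$ where $d$ has a second order expansion, hence almost everywhere. Let $w=\nabla d(x)$ and $H=D^2d(x)$, and let $y=x-d(x)w$ be the nearest point of $F'$.

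If $y+h\in F'$, then $d(x+h)\leq d(x)$. Consequently, for each $\eta>0$ the function
\[
\phi(y+h)=w\cdot h+\tfrac12(Hh\cdot h-\eta|h|^2)
\]
has a local maximum on $F'$ at $y$. By (V3), the trace of $H$ on $w^\perp$ is at most $0$. Also $Hw\cdot w=0$, because $d$ is affine on $[y,x]$. This proves the claim.

5. For $x\in\R^l\setminus\{0\}$ let $\vartheta'(x)$ and $\vartheta''(x)$ be the spherical distances from $x/|x|$ to $S'$ and $S''$. Let $p$ be the midpoint of a shortest geodesic from $S'$ to $S''$. Near $p$ we have $d=|x|\sin\vartheta'$, so $\vartheta'$ is semiconcave there. Almost everywhere, $x\cdot\nabla\vartheta'=0$ and $|\nabla\vartheta'|=1/|x|$. Hence
\[
0\geq\Delta d=\frac{(l-2)\sin\vartheta'}{|x|}+|x|\cos\vartheta'\,\Delta\vartheta'.
\]
The singular part of the Laplacian of a semiconcave function is nonpositive. Thus, near $p$, the distribution $\Delta\vartheta'$ is bounded above by a negative constant. The same holds for $\vartheta''$. But $\vartheta'+\vartheta''\geq2\alpha$, with equality at $p$, which violates the minimum principle.
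\end{proof}

\subsection{End of the proof of Theorem \ref{T1}.}
1. Fix $\delta\leq\delta_0$ and suppose that the statement fails with $\Lambda=k^2$ for every $k$. After rescaling by $kr$ we obtain an admissible sequence with $O_k=B_k$, such that two components of $\I_k^\delta$ meet $B_{1/k}$. Let $G'_k$ be one of them, and set $G''_k=\I_k^\delta\setminus G'_k$.

Along a subsequence, the distance functions from $G'_k$ and $G''_k$ converge locally uniformly. Let $F'$ and $F''$ be the zero sets of the limits. Both contain $0$. By Lemma \ref{large},
\begin{equation}\label{both}
\liminf_k\mu_k\big(G'_k\cap\I_k^{\delta_1}\cap B_r(x)\big)\geq cr^{n-1}\qquad(x\in F',\ r>0),
\end{equation}
and likewise for $G''_k$ and $F''$. Hence $F',F''\subset\Sigma$, $\mu(F')>0$ and $\mu(F'')>0$. Near a point outside $F'\cup F''$, each $u_k$ with $k$ large stays within $\delta$ of one well, so $\chi$ is constant there. Thus $\Sigma=F'\cup F''$.

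2. Let $K=F'\cap F''$. Suppose that at some $x\in K$ a tangent cone of $\mu$ is supported on a book. Rescaling $u_k$ around $x$ along a diagonal sequence gives an admissible sequence converging to this cone. The rescaled indicator functions of $G'_k$ are locally constant on the diffuse interface, so they satisfy \eqref{small}. The first relation in \eqref{const} then contradicts \eqref{both} and its analogue for $F''$. By (V2), $\Ha^{n-2}(K)=0$.

3. Fix $\rho,\eta>0$. Cover $K\cap\bar B_\rho$ by finitely many open balls of radii $r_i<1$ with $\sum r_i^{n-2}<\eta$, and let $U$ be their union. Multiplying standard cutoffs, we obtain a smooth $\zeta:\R^n\to[0,1]$ that vanishes on $U$, equals $1$ outside the doubled balls, and satisfies $\int(|\nabla\zeta|+1-\zeta)\,d\mu\leq C\eta$.

The compact sets $(F'\cap\bar B_\rho)\setminus U$ and $(F''\cap\bar B_\rho)\setminus U$ are disjoint. Choose a smooth $g:\R^n\to[0,1]$ equal to $1$ near the first and to $0$ near the second. Then $f=\zeta g$ satisfies
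\[
\int_{\bar B_\rho}\big(|\nabla f|+|f-\mathbf 1_{F'}|\big)\,d\mu\leq C\eta.
\]
Let $\rho\to\infty$ and $\eta\to0$ slowly compared with $k$. We find that $(\mu\res F',\mu\res F'')$ is a splitting with both parts nonzero, contrary to Proposition \ref{indec}.\qed

\section{Proof of Theorem \ref{T2}.}\label{S3}
Take $\epsilon=1$. The constant $\Lambda$ is chosen last, so that all balls used below lie well inside $O$. Let $X$ be a maximal subset of $\I^\delta$ with mutual distances at least $\frac14$. By \eqref{basic}, there are disjoint balls $B_c(x)\subset\I^{\delta/2}$, $x\in X$, with $c\leq\frac18$. Each carries energy bounded below. So \eqref{basic} and Lemma \ref{large} give
\begin{equation}\label{ahl}
c\rho^{n-1}\leq\#(X\cap B_\rho(x))\leq C\rho^{n-1}\qquad(x\in\I^\delta,\ \rho\geq\tfrac14).
\end{equation}
Statement (i) follows.

For $x,x'\in X$ write $x\sim x'$ if $|x-x'|<\frac12$. For $S\subset X$, let $\partial S$ be the set of endpoints of the edges joining $S$ to $X\setminus S$. Theorem \ref{T1} implies
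\begin{equation}\label{near}
x\in S,\quad x'\in X\setminus S\quad\Longrightarrow\quad\dist(x,\partial S)\leq C(1+|x-x'|).
\end{equation}
Indeed, $x$ and $x'$ are joined in $\I^\delta$ by a path of diameter at most $C(1+|x-x'|)$. The balls $B_{1/4}(y)$, $y\in X$, cover this path. Some point of the path therefore lies both in a ball with $y\in S$ and in a ball with $y\notin S$.

\begin{lemma}\label{weak}
For each $\theta>0$ there are $\Lambda_1,c_1>0$ with the following property. Let $x\in X$, $\rho\geq\frac12$ and $B_{2\Lambda_1\rho}(x)\subset O$. If $S$ and $X\setminus S$ each have at least $\theta\rho^{n-1}$ points in $B_\rho(x)$, then
\[
\#(\partial S\cap B_{\Lambda_1\rho}(x))\geq c_1\rho^{n-2}.
\]
\end{lemma}
\begin{proof}
1. Suppose that for every $k$ there is a counterexample with $\Lambda_1=k^2$, $c_1=1/k$ and $x=0$. We suppress the index $k$. By \eqref{near}, for large $k$,
\[
1\leq\#(\partial S\cap B_{k^2\rho})<\rho^{n-2}/k.
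\]
This is absurd if $n=2$. Otherwise it forces $\rho\to\infty$.

2. Put $d'=\dist(\cdot,S)$, $d''=\dist(\cdot,X\setminus S)$ and $d=\min\{d',d''\}$. Define
\[
f=\min\{1,(d''-d')^+\},\qquad E=\{|d'-d''|\leq1\}.
\]
Then $|\nabla f|\leq2$. Outside $E$, $f$ is locally constant with value $0$ or $1$.

Let $z\in E\cap B_{k\rho}$. By \eqref{near} there is $y\in\partial S\cap B_{k^2\rho}$ with $|y-z|\leq C(1+d(z))$. By \eqref{decay},
\[
e_1(u)(z)\leq Ce^{-cd(z)}\leq C'e^{-c'|y-z|}.
\]
Summing over $y$ and integrating, we get
\begin{equation}\label{ener}
J^1_{E\cap B_{k\rho}}(u)\leq C\#(\partial S\cap B_{k^2\rho})\leq C\rho^{n-2}/k.
\end{equation}

3. The maps $u_k=u(\rho\,\cdot)$ form an admissible sequence with $\epsilon_k=1/\rho$. By \eqref{ener}, the functions $f_k=f(\rho\,\cdot)$ satisfy \eqref{split}. The ball $B_c(y)$ lies in $E\cup\{f=1\}$ if $y\in S$, and in $\{f=0\}$ if $y\in X\setminus S$. Hence both $\int_{B_2}f_k\,d\mu_k$ and $\int_{B_2}(1-f_k)\,d\mu_k$ are at least $c\theta-o(1)$. This contradicts Proposition \ref{indec}.
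\end{proof}

We now prove the remaining statements, with $x_0=0$.

1. \emph{An isoperimetric inequality on $X$.} We use the boxing argument of Gustin \cite{Gu}. Suppose that $S$ contains at most half of $X\cap B_r$. For $x\in S\cap B_r$ consider the proportion of points of $X\cap B_\rho(x)$ that are not in $S$, for $\rho=\frac14,\frac12,1,\ldots$. It is zero for $\rho=\frac14$. By \eqref{ahl}, it is at least a constant $c_2\in(0,\frac12]$ for the first $\rho\geq2r$.

Let $\rho(x)\leq4r$ be the first radius at which the proportion is at least $c_2$. At the preceding radius, $S$ contains at least half of the points. So Lemma \ref{weak} applies to $B_{\rho(x)}(x)$ with a fixed $\theta$. By Vitali's lemma choose disjoint balls $B_{\Lambda_1\rho_i}(x_i)$, $\rho_i=\rho(x_i)$, whose triples cover $S\cap B_r$. Then
\begin{equation}\label{box}
\#(S\cap B_r)\leq C\sum\rho_i^{n-1},\qquad\sum\rho_i^{n-2}\leq C\#(\partial S\cap B_{Cr}).
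\end{equation}
Since $(n-1)/\kappa=n-2+\frac1n$, it follows that
\[
\#(S\cap B_r)^{1/\kappa}\leq Cr^{1/n}\#(\partial S\cap B_{Cr}).
\]
Given $g:X\to\R$, let $\xi$ be a median of $g$ on $X\cap B_r$. Apply the last inequality to $\{g>t\}$ for $t>\xi$ and to $\{g<t\}$ for $t<\xi$. Integration in $t$ and Minkowski's inequality yield
\begin{equation}\label{disc}
\Big(\sum_{x\in X\cap B_r}|g(x)-\xi|^\kappa\Big)^{1/\kappa}\leq Cr^{1/n}\sum_{x\in X\cap B_{Cr}}\sum_{x'\sim x}|g(x)-g(x')|.
\end{equation}

2. \emph{Proof of (ii).} For $x\in X$ let $U_x$ be the union of the balls $B_1(y)$ with $y\in\I^\delta\cap B_{1/4}(x)$. These sets cover $\Nb$ with bounded overlap. Each $U_x$ lies in $B_{5/4}(x)$ and is star-shaped with respect to every point of $B_{3/4}(x)$. It therefore satisfies the Sobolev--Poincar\'e inequality with a dimensional constant.

Let $g(x)$ be the mean of $f$ on $B_{1/4}(x)$. If $x'\sim x$, then $B_{1/4}(x')\subset U_x$. Thus
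\[
\|f-g(x)\|_{L^\kappa(U_x)}+\sum_{x'\sim x}|g(x)-g(x')|\leq C\int_{U_x}|\nabla f|.
\]
Together with \eqref{disc} for the radius $r+2$, this gives
\[
\|f-\xi\|_{L^\kappa(\Nb\cap B_r)}\leq Cr^{1/n}\int_{\Nb\cap B_{Cr}}|\nabla f|.
\]
Dividing by $r^{(n-1)/\kappa}$ we obtain (ii).

3. \emph{Proof of (iii).} Let $x,x'\in X\cap B_{r+2}$. Let $g$ be the graph distance from $x$, truncated at an arbitrary height. It changes by at most $1$ along each edge. By \eqref{ahl} and \eqref{disc}, its mean oscillation on $X\cap B_\rho(y)$ is at most $C\rho$, for $y\in\{x,x'\}$ and $1\leq\rho\leq20r$. Comparing means over dyadic balls gives $|g(x)-g(x')|\leq Cr$, independently of the truncation. So $x$ and $x'$ are joined by at most $Cr$ edges, each a segment in $\Nb$. Every point of $U_x$ is joined to $x$ by a segment in $\Nb$, and (iii) follows.

4. \emph{Ends.} Let $n\geq3$, let $u$ be entire, and let $G$ be an unbounded component of $\I^\delta\setminus\bar B_R$. By Theorem \ref{T1}, two points of $\I^\delta\setminus B_{R+C}$ at distance less than $1$ belong to the same component of $\I^\delta\setminus\bar B_R$. Hence $S=X\cap G$ is infinite and $\partial S$ is finite. By \eqref{box}, for every $r$ the smaller of $S\cap B_r$ and $(X\setminus S)\cap B_r$ has at most $C(\#\partial S)^{(n-1)/(n-2)}$ points. Therefore $X\setminus S$ is finite and $\I^\delta\setminus G$ is bounded.\qed

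\subsection{Application to the Harnack inequality.}
Corollary \ref{Har} now follows by the method of \cite{BG,Mo}. Rescale so that $r=1$ and $x_0=0$. After adding a small constant, we may assume $\inf h>0$. All norms below refer to $\lambda$.

If $f$ vanishes outside $B_2$, then Theorem \ref{T2}(i),(ii), applied to $f^2$, gives
\[
\|f\|_{2\kappa}^2\leq C\big(\|\nabla f\|_2^2+\|f\|_2^2\big).
\]
The test functions need not vanish on $\partial\Nb$, so the Caccioppoli inequalities for powers of $h$ hold with Euclidean radial cutoffs. Moser's iteration then gives, with $C$ independent of $p$,
\[
\sup_{\Nb\cap B_s}h^p\leq\frac C{(t-s)^{2n}}\int_{B_t}h^p\,d\lambda\qquad(1\leq s<t\leq2,\ 0<|p|\leq1).
\]
Testing with $\eta^2/h$, for a cutoff $\eta$ on a sufficiently large fixed ball, bounds $\int\eta^2|\nabla\log h|^2d\lambda$. By Theorem \ref{T2}(ii) there is $\xi$ with $\int_{B_2}|\log h-\xi|\,d\lambda\leq C$.

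We now use the Bombieri--Giusti lemma \cite[Lemma 3]{Mo}. It states that a positive function $g$ is bounded on the inner ball by a controlled constant if it satisfies the displayed bounds for $0<p\leq1$ and if $\lambda(B_2\cap\{\log g>t\})\leq C/t$ for all $t>0$. Applying it to $e^{-\xi}h$ and to $e^\xi/h$ proves the Harnack inequality. For an entire minimizer, apply this inequality to $h-\inf h$ and let $r\to\infty$.\qed

\section{Proof of Theorem \ref{T3}.}\label{S4}
Take $\epsilon=1$.

1. \emph{Proof of (i).} We have $|u(x)-b|>\delta$. By Lemma \ref{dens}, the set $\{|u-b|>\delta/2\}$ has measure at least $cr^n$ in $B_{r/2}(x)$. Let $C\leq\rho\leq r/2$. By Lemma \ref{large} and \eqref{basic}, a $\rho$-separated subset of $\I^{\delta/2}\cap B_r(x)$ has at most $C(r/\rho)^{n-1}$ points. So the $\rho$-neighborhood of $\I^{\delta/2}$ has measure at most $C\rho r^{n-1}$ in $B_{r/2}(x)$.

Take $\rho$ to be a small fixed multiple of $r$. Then some $y\in B_{r/2}(x)$ satisfies $|u(y)-b|>\delta/2$ and $B_\rho(y)\cap\I^{\delta/2}=\emptyset$. This ball lies in $\Omega_a$.

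2. \emph{Proof of (ii).} Suppose that the claim fails with $C_T=k$ for every $k$. Rescaling by $\rho$ around $x$ gives an admissible sequence. The set $\{\chi=a\}$ minimizes perimeter in $\R^n$ and contains the unit balls centered at the limits of the two points. By the theorem of Almgren and De Giorgi (\cite[Theorem 1]{BG}; see also \cite[Theorem 5.1]{J}), the open set $\{\chi=a\}\setminus\Sigma$ is connected. Join the two limit points by a polygon in this set. Near the polygon $u_k\to a$ uniformly, which gives the required path for large $k$, a contradiction.

3. \emph{Large balls in $\Omega_a$ are connected to each other.} Let $C$ be the constant in (i), $T=5C$ and $\rho_0=\max\{1,C_T\}$. Suppose that $B_{\rho_0}(x)\subset\Omega_a$. Iterating (i) gives balls $B_{2^j\rho_0}(x_j)\subset\Omega_a$ with $x_0=x$ and $|x_{j+1}-x_j|\leq2C2^j\rho_0$. By (ii), consecutive centers are joined in $\Omega_a$. Do the same for a second ball $B_{\rho_0}(y)\subset\Omega_a$. For large $j$ we have $|x_j-y_j|\leq T2^j\rho_0$. Hence $x$ and $y$ are joined in $\Omega_a$.

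4. \emph{Each nodal domain reaches a well.} In the setting of (iii), $\Delta u=u^3-u$ and $|u|<1$. Let $D$ be a component of $\{u>0\}$, and suppose that $s=\sup_Du<1$. The Lipschitz function $w=u\mathbf 1_D$ satisfies $\Delta w\geq-w$. The function $\tilde u=u-2w$ has the same energy density as $u$. We shall gain energy by smoothing its corner.

For $\psi\in C_c^{1,1}$ with $|\psi|\leq1$, the equation for $u$ gives
\begin{equation}\label{flip}
\int\big(e_1(\tilde u-\psi)-e_1(\tilde u)\big)\leq-2\int w\big(\Delta\psi+(1-w^2)\psi\big)+C\|\psi\|_{H^1}^2.
\end{equation}
Let $\phi$ be the square of the first Dirichlet eigenfunction of $B_\ell$, extended by zero. Take $\ell\geq2\sqrt n$ so large that $\Delta\phi\geq-\frac12(1-s^2)\phi$. For the rest of this step constants may depend on $s$. For $j\in\mathbb Z^n$ set $\phi_j=\phi(\cdot-j)$ and $t_j=\int w\phi_j$, and let
\[
\psi=\gamma\sum_{|j|\leq r}t_j\phi_j.
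\]
Then $\int w\psi=\gamma\sum t_j^2$ and $\|\psi\|^2_{H^1}\leq C\gamma^2\sum t_j^2$. For a small fixed $\gamma>0$, the right side of \eqref{flip} is at most $-c\sum_{|j|\leq r}t_j^2$. The local maximum estimate for subsolutions gives $w\leq Ct_j$ on the unit cube centered at $j$. So the gain is at least $cV(r-\ell)$, where $V(r)=\int_{B_r}w^2$.

Let $\eta$ be a cutoff equal to $1$ on $B_{r+\ell}$ and to $0$ outside $B_{r+\ell+1}$. Compare $u$ with $u-2\eta w-\psi$. In the shell between these balls the energy density increases by at most $C(|\nabla w|^2+w^2)$. By minimality and the Caccioppoli inequality for $w$,
\[
V(r-\ell)\leq C\big(V(r+\ell+2)-V(r-\ell)\big).
\]
Thus $V$ grows exponentially, whereas $V(r)\leq Cr^n$. We conclude that $\sup_Du=1$.

5. \emph{Proof of (iii).} Since $u$ is not constant, $\I^\delta\neq\emptyset$ for small $\delta$, and (i) shows that $u$ takes both signs. The positive function $1-u$ solves $\Delta(1-u)=u(1+u)(1-u)$. By Step 4 and the classical Harnack inequality, every component of $\{u>0\}$ contains a ball of radius $\rho_0$ on which $1-u\leq\delta$. By Step 3 there is only one component. The same holds for $\{u<0\}$.

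By the strong maximum principle and analyticity, $u$ changes sign near each of its zeros. Hence $\{u\leq0\}$ is the closure of $\{u<0\}$, and so is connected. By \eqref{ckl}, $\{u=0\}=\partial\{u>0\}$ is connected.\qed

\section{The necessity of the strict triangle inequality.}\label{S5}
We prove Proposition \ref{Nec}. Suppose that $\sigma_{ab}=\sigma_{ap}+\sigma_{pb}$ for three distinct wells. Fix a small $s>0$. In $Q=(-1,1)^n$ let $\chi$ equal $a$, $p$, $b$ on $\{x_n<-s\}$, $\{|x_n|<s\}$, $\{x_n>s\}$ respectively.

Reparametrizing almost optimal paths from $a$ to $p$ and from $p$ to $b$ gives maps $U_\epsilon(x_n)$ with
\[
|U_\epsilon|\leq M,\quad U_\epsilon(-1)=a,\quad U_\epsilon(1)=b,\quad U_\epsilon\to\chi\ \text{in }L^1,\quad J^\epsilon_Q(U_\epsilon)\to2^{n-1}\sigma_{ab}.
\]
Let $u_\epsilon$ minimize $J^\epsilon_Q$ with boundary values $U_\epsilon$. By radial projection we may assume $|u_\epsilon|\leq M$.

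On each vertical segment, the normal derivative and the potential already contribute at least $\sigma_{ab}$. Hence $\epsilon\int_Q|\partial_1u_\epsilon|^2\to0$. For $q\in A$, the Cauchy--Schwarz inequality gives
\[
\int_Q|\partial_1d_W(q,u_\epsilon)|\leq\int_Q\sqrt{2W(u_\epsilon)}\,|\partial_1u_\epsilon|\to0.
\]
Integrating from the face $x_1=-1$, we get $d_W(q,u_\epsilon)-d_W(q,U_\epsilon)\to0$ in $L^1$. Thus $u_\epsilon\to\chi$ in $L^1$. By Lemma \ref{dens}, the convergence is locally uniform away from $\{x_n=\pm s\}$.

For small $\epsilon$, therefore, $\Nb\cap B_{1/2}$ misses $\{|x_n|\leq s/2\}$, while $\I^\delta$ has points close to both $(0,s)$ and $(0,-s)$. Given $\Lambda$, choose $s$ with $(4\Lambda+2)s<\frac12$. Take $r=4s$ and $x_0\in\I^\delta$ near $(0,s)$. Then $\I^\delta\cap B_r(x_0)$ meets two components of $\I^\delta\cap B_{\Lambda r}(x_0)$. The function $\mathbf 1_{\{x_n>0\}}$ is locally constant on the layer and violates both inequalities.\qed

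\section{Appendix}
Only $h_1$ is assumed here. Until Lemma \ref{limit}, $\epsilon=1$ and $u$ is a minimizer in $O$. It solves $\Delta u=W_z(u)$. Interior estimates, and comparison with a map interpolating between $u$ and a well across a shell of unit width, give
\begin{equation}\label{basic}
|\nabla u(x)|\leq C\ \text{ if }B_1(x)\subset O,\qquad J^1_{B_r(x)}(u)\leq Cr^{n-1}\ \text{ if }r\geq1,\ B_{r+1}(x)\subset O.
\end{equation}

\begin{lemma}\label{climb}
Let $\delta\leq\delta_1$, $x\in\I^\delta$ and $\rho=C_0(1+\log(\delta_1/\delta))$. If $\bar B_\rho(x)\subset O$, then $x$ is joined in $\I^\delta\cap B_\rho(x)$ to a point where $\dist(u,A)\geq2\delta_1$. Moreover, whenever $B_1(x)\subset O$,
\begin{equation}\label{decay}
e_1(u)(x)\leq C\exp\big(-c\dist(x,\I^{\delta_1}\cup\partial O)\big).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $s=\dist(u(x),A)<2\delta_1$, and set $\delta'=\max\{\delta,s/2\}$. Let $D$ be the component of $\I^{\delta'}\cap B_{r_0}(x)$ containing $x$, with $r_0$ to be chosen. We claim that $\dist(u,A)\geq2s$ somewhere in $D$.

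Otherwise $q=|u-a|\in(s/2,2s)$ on $D$ for a single $a$. Convexity of $W$ near $a$ gives $\Delta q^2\geq2(u-a)\cdot W_z(u)\geq2nc_0s^2$, where $c_0>0$ depends only on $n$ and $W$. So $q^2(y)-c_0s^2|y-x|^2$ is subharmonic in $D$. It equals $s^2$ at $x$. It is less than $s^2$ on $\partial D$ if $c_0r_0^2>3$. This contradiction proves the claim.

Iterating the claim gives the first assertion. It follows that $\dist(u(x),A)$ decays exponentially in $\dist(x,\I^{\delta_1}\cup\partial O)$. Interior gradient estimates then give \eqref{decay}.
\end{proof}

The next lemma localizes the density estimate of Caffarelli and C\'ordoba \cite{CC}, proved for systems in \cite{AF}, to an arbitrary open set. The folding map in its proof is the one from the cut-off lemma of \cite[Chapter 4]{AFS}.

\begin{lemma}\label{dens}
Let $\delta\leq\delta_1$ and $a\in A$. Let $D\subset O$ be open, with $|u-a|\leq\delta$ on $\partial D\cap O$. Suppose that $x\in D$ and $|u(x)-a|\geq2\delta$. If $r\geq1$ and $B_{2r}(x)\subset O$, then
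\[
|D\cap\{|u-a|>\delta\}\cap B_r(x)|\geq cr^n.
\]
\end{lemma}
\begin{proof}
1. Take $x=0$. Set $w=(|u-a|-\delta)^+\mathbf 1_D$ and $V(t)=\int_{B_t}w$. The function $w$ is bounded and $|\nabla w|\leq C$ in $B_r$, so $V(1)\geq c$. It suffices to prove $V(r)\geq cr^n$.

Define $\tilde u=u$ where $w=0$, and
\[
\tilde u=a+(2\delta-|u-a|)^+\frac{u-a}{|u-a|}\quad\text{where }w>0.
\]
Then $\tilde u$ is locally Lipschitz, $|\nabla\tilde u|\leq|\nabla u|$, $|\tilde u-u|\leq2w$ and $W(\tilde u)\leq W(u)$. By convexity of $W$ near $a$, also $W(u)-W(\tilde u)\geq cw$ on $\{w\leq2\delta\}$.

2. Let $2\leq t\leq r-1$ and $\omega=V(t+1)-V(t-1)$. Let $\eta$ be a cutoff equal to $1$ on $B_t$ and to $0$ outside $B_{t+1}$, with $|\nabla\eta|\leq1$. The competitor $v=u+\eta(\tilde u-u)$ satisfies $|\nabla v|\leq|\nabla u|+2w$ and $W(v)\leq W(u)+Cw$. Minimality gives
\begin{equation}\label{gain}
\int_{B_t\cap\{w\leq2\delta\}}w\leq C\omega.
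\end{equation}
Apply the Sobolev inequality to the product of $\min\{(w-\delta)^+,\delta\}$ with a cutoff between $B_{t-1}$ and $B_t$. Using \eqref{gain}, we get
\[
|B_{t-1}\cap\{w>2\delta\}|^{\frac{n-1}n}\leq C|B_t\cap\{\delta<w<2\delta\}|+C\omega\leq C\omega.
\]
Hence $V(t-1)\leq C(\omega+\omega^{n/(n-1)})$. As $V(t-1)\geq c$, this implies
\[
V(t+1)\geq V(t-1)+cV(t-1)^{\frac{n-1}n}.
\]
Iteration yields $V(r)\geq cr^n$.
\end{proof}

For $\chi\in BV_{\rm loc}(\R^n;A)$, let $\mu_\chi$ be $\Ha^{n-1}$ restricted to the jump set, with weight $\sigma_{ab}$ on the interface between $a$ and $b$. Let $\nu$ be the unit normal. We use Baldo's theorem \cite{B} (see also \cite{BCG}) in the following form. On a ball, uniformly bounded sequences with bounded energies $J^{\epsilon_k}$, $\epsilon_k\to0$, are precompact in $L^1$, and their limits are $A$-valued $BV$ maps. Moreover, $J^{\epsilon_k}$ $\Gamma$-converges in $L^1$ to the total mass of $\mu_\chi$.

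Parts (i) and (ii) below are standard; compare \cite{SS,G2}. Part (iii) is a weighted version of the stress tensor argument of \cite{LM,LS}.

\begin{lemma}\label{limit}
An admissible sequence has a subsequence with the following properties.
\begin{enumerate}
\item[(i)] $u_k\to\chi$ in $L^1_{\rm loc}$ and $\mu_k\rightharpoonup\mu=\mu_\chi$. The partition $\chi$ is minimizing under compactly supported changes, and $\mu(B_r(x))\leq Cr^{n-1}$ for all $x,r$.
\item[(ii)] $u_k\to\chi$ locally uniformly outside $\spt\mu$.
\item[(iii)] Let $f_k:O_k\to[0,1]$ be locally Lipschitz, with $\int_{B_\rho}|\nabla f_k|\,d\mu_k\to0$ for all $\rho$ and $f_k\mu_k\rightharpoonup\mu'$. Then $\mu'$ is the weight of a stationary rectifiable varifold. In particular, so is $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. By \eqref{basic} and Baldo's theorem, we may assume $u_k\to\chi$ and $\mu_k\rightharpoonup\mu\geq\mu_\chi$, with the stated growth bound. Let $\tilde\chi=\chi$ outside $B_\rho$, and let $\rho'>\rho$. Take a recovery sequence $v_k$ for $\tilde\chi$ in $B_{\rho'}$, projected so that $|v_k|\leq M$.

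Divide $B_{\rho'}\setminus B_\rho$ into shells of width $\epsilon_k$. On one of them the integral of
\[
e_k+e_{\epsilon_k}(v_k)+\epsilon_k^{-1}|u_k-v_k|
\]
tends to zero. Up to a constant, this integral bounds the energy of the linear interpolation between $v_k$ and $u_k$ across that shell. Minimality gives $\mu(B_\rho)\leq\mu_{\tilde\chi}(B_{\rho'})$. Let $\rho'\downarrow\rho$. The choice $\tilde\chi=\chi$ gives $\mu=\mu_\chi$, and general $\tilde\chi$ gives the minimality of $\chi$.

Statement (ii) follows from the $L^1$ convergence and Lemma \ref{dens} with $D=O_k$.

2. For $a\in A$ we have $|\nabla d_W(a,u_k)|\leq\sqrt{2W(u_k)}\,|\nabla u_k|\leq e_k$. On the reduced boundary of $\{\chi=a\}$ we have $|Dd_W(a,\chi)|=\mu$. Hence $\sqrt{2W(u_k)}\,|\nabla u_k|\,dx\rightharpoonup\mu$. It follows that $\sqrt{\epsilon_k}|\nabla u_k|-\sqrt{2W(u_k)/\epsilon_k}\to0$ in $L^2_{\rm loc}$, and so
\begin{equation}\label{equi}
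e_k-\epsilon_k|\nabla u_k|^2\to0\quad\text{in }L^1_{\rm loc}.
\end{equation}

Let $P_k=(\epsilon_k\partial_iu_k\cdot\partial_ju_k)_{ij}$. Along a subsequence $P_k\,dx\rightharpoonup P\mu$, where $P\geq0$ and $\tr P=1$. For each unit vector $w$,
\[
|\partial_wd_W(a,u_k)|\leq W(u_k)/\epsilon_k+\tfrac12P_kw\cdot w.
\]
In the limit, $|w\cdot\nu|\leq\frac12(1+Pw\cdot w)$ holds $\mu$-almost everywhere, simultaneously for a dense set of $w$. Thus $P\nu\cdot\nu\geq1$, which forces $P=\nu\otimes\nu$.

3. A weak limit of $f_kP_k\,dx$ lies between $0$ and $\nu\otimes\nu\,\mu$, and by \eqref{equi} its trace is $\mu'$. It therefore equals $\nu\otimes\nu\,\mu'$. The tensor $T_k=e_k\mathrm{Id}-P_k$ is divergence free by the Euler--Lagrange equation, and $|T_k|\leq Ce_k$. For $Y\in C_c^1(\R^n;\R^n)$ we conclude that
\[
\int(\mathrm{Id}-\nu\otimes\nu):\nabla Y\,d\mu'=\lim\int f_kT_k:\nabla Y=-\lim\int T_k\nabla f_k\cdot Y=0.\qedhere
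\]
\end{proof}

\end{document}
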